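# Identity testing for general noncommutative circuits in quasipolynomial time

Claude

*Autonomous unpublished manuscript*

## Abstract

A noncommutative arithmetic circuit with $s$ gates can have exponential degree and doubly exponentially many monomials. The known identity tests for general circuits take exponential time. We prove that a nonzero polynomial computed by such a circuit is not an identity for matrices of dimension $s^{O(\log s)}$. This gives a randomized black-box identity test in quasipolynomial time, with no restriction on degree, depth, sparsity or homogeneity.

We also prove that every nonzero polynomial identity of $K\times K$ matrices requires algebraic branching programs of size $2^{2^{\Omega(\sqrt{\log K})}}$. For identities of degree polynomial in $K$, the bound improves to $2^{K^{\Omega(1)}}$. The results hold in characteristic zero and in every fixed positive characteristic.

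## 1. Introduction

A polynomial $f\in F\langle x_1,\dots,x_n\rangle$ is an *identity of $M_K$* if it vanishes on generic $K\times K$ matrices, that is, matrices whose entries are independent commuting indeterminates. The black-box test of Bogdanov and Wee [BW05] evaluates $f$ on random matrices. Its cost depends on the following question.

> If $f\neq0$ has a small circuit, how large must $K$ be to ensure that $f$ is not an identity of $M_K$?

Finding an efficient randomized test for general noncommutative circuits is a well-known open problem [AJMR19, BR25]. Bogdanov and Wee also conjectured that identities of $M_K$ require branching programs of size exponential in $K$.

### Previous results

| Class of polynomials | Sufficient dimension | Source |
|---|---|---|
| Degree $D$ | $\lfloor D/2\rfloor+1$ | [AL50, BW05] |
| At most $T$ monomials | $O(\log T)$ | [AJMR19] |
| At most $T$ terms in a free group algebra | $O(\log T)$ | [ACDM19] |
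| $+$-regular circuits of size $s$ and $+$-depth $d$ | $s^{O(d^2)}$ | [BR25] |
| Homogeneous circuits of size $S$ and constant depth $\Delta-1$ | $O(\log^\Delta S)$ | [LS26] |
| General circuits of size $s$ | $2^{O(s)}$ | degree bound |

Recent work constructs explicit hitting points for formulas and branching programs [OAI26, B+26, Lu26]. Their dimension is polynomial in the size of the formula or program, so it is exponential in the size of a circuit. To my knowledge, no subexponential identity test was known for general circuits, and no superpolynomial branching program lower bound was known for arbitrary identities of $M_K$.

### New results

Throughout, $p$ is a prime and **all fields have characteristic $0$ or $p$**. In characteristic zero one may take $p=2$. Logarithms are to base two.

Circuits have fan-in two, and their size counts all gates, including inputs. An algebraic branching program (ABP) is an acyclic graph with a source, a sink and affine linear edge labels. It computes the sum, over source-to-sink paths, of the ordered products of labels. Its size is its number of vertices.

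**Theorem 1 (circuits).** A nonzero polynomial computed by a noncommutative circuit of size $s\ge2$ is not an identity of $M_K$ for any
$$K\ \ge\ 2p\,(25p\,s^2)^{\lceil\log s\rceil}.$$
Hence, for fixed $p$, there is a randomized black-box identity test making one query of dimension $s^{O(\log s)}$. For an explicitly given circuit over $\mathbb Z$ of bit length $N$, identity testing takes randomized time $N^{O(\log N)}$, with one-sided error.

**Theorem 2 (branching programs).** A nonzero polynomial computed by an ABP of size $S\ge4$ is not an identity of $M_K$ for any
$$K\ \ge\ 2p\,(25p\log^2S)^{\lceil\log\log S\rceil}.$$
Hence, for fixed $p$, every nonzero identity of $M_K$ requires ABP size $2^{2^{\Omega(\sqrt{\log K})}}$. If its degree is at most $K^a$ for a constant $a\geq 1$, it requires size $2^{\Omega(K^{\delta})}$, where $\delta=1/(4\lceil\log 2a\rceil)$.

Section 7 extends the dimension bound to circuits with logarithmically many nested inverses.

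These bounds are quasipolynomial. I do not prove a polynomial dimension bound or the full exponential conjecture of Bogdanov and Wee. For sparse polynomials and constant-depth circuits, the specialized bounds in the table remain better.

### The idea

We start from the *skip-and-encode* automaton of Arvind, Chatterjee, Datta and Mukhopadhyay [ACDM19], which builds on [AJMR19]. It cuts a word at guessed positions. The letters at the cuts are encoded by commuting variables. The segments between cuts are skipped by small blocks of states. An isolation lemma shows that logarithmically many cuts suffice for a sparse polynomial.

We replace each skip block by a generic $k\times k$ substitution. Suppose dimension $k$ suffices for degree $D$. A word of length $D^2$ can be cut into at most $D$ segments that these blocks can handle. Two further steps keep the automaton small.

1. A rank version of the isolation lemma shows that polylogarithmically many distinct blocks suffice (Section 3). This step is related to rank concentration [ASS13] and seed recycling [FS13].
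2. The order in which the blocks are visited defines an outer polynomial of degree at most $D$. Testing it in separate memory would cost another factor $k$. We show that it can be tested in the same $k$ dimensions (Section 4), much as memory is reused in catalytic computation [BCKLS14]. The reason is that a cyclic shift of $p$-power order is unipotent in characteristic $p$.

Squaring the degree therefore multiplies the dimension by only a polylogarithmic factor.

## 2. Width

The *width* of a tensor $G\in V_1\otimes\dots\otimes V_m$ is the maximum, over $0\le j\le m$, of its rank as an element of
$$(V_1\otimes\dots\otimes V_j)\otimes(V_{j+1}\otimes\dots\otimes V_m).$$
The spaces may be infinite-dimensional. We use two elementary facts.

- **(W1)** Width does not increase when we group consecutive factors, apply a linear map or functional to a factor, or extend the field.
- **(W2)** Suppose the coordinates of $G$ in fixed bases lie in a valuation ring. Reduction modulo the maximal ideal does not increase width, because vanishing minors still vanish.

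Let $V$ be the span of $x_1,\dots,x_n$. A homogeneous polynomial $f=\sum_w f_w w$ of degree $d$ is a tensor in $V^{\otimes d}$. Its width is the largest rank of its Nisan matrices [Nis91],
$$(f_{uv})_{|u|=j,\ |v|=d-j}.$$

**Lemma 3.** Suppose $f\neq 0$ has an ABP of size $S$, or a circuit of size $s$ with $S=2^s$. Then $\deg f<S$, and every homogeneous component of $f$ has width at most $S$.

*Proof.* For a word $u$, put $\partial_uf=\sum_v f_{uv}v$. Let $H_f$ be the span of all $\partial_u f$, including $f$ itself.

Each Nisan matrix is a submatrix of $(f_{uv})_{u,v}$, which has rank $\dim H_f$. The derivatives by the prefixes of a longest word of $f$ have distinct degrees, so $\deg f<\dim H_f$. It remains to show $\dim H_f\le S$.

For an ABP, consider the polynomials computed from each vertex to the sink. By reverse topological induction, their span is closed under every $\partial_{x_l}$. It therefore contains $H_f$.

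For a circuit, an input has $\dim H_f\le2$. Also $H_{f+g}\subseteq H_f+H_g$ and $H_{fg}\subseteq H_f\,g+H_g$. So the $j$th gate in topological order has $\dim H_f\le 2^j$. ∎

Let $\mathsf H(k,D,W)$ denote the following statement.

> Over every field of characteristic $0$ or $p$, and in any number of variables, no nonzero homogeneous polynomial of degree at most $D$ and width at most $W$ is an identity of $M_k$.

This statement remains true when $k$ increases, or when $D$ or $W$ decreases. Moreover,
$$\mathsf H(k,D,W)\quad\text{holds whenever }k>D. \tag{1}$$
Indeed, for $f$ of degree $d<k$, substitute $x_l\mapsto\sum_{j=1}^d c_{l,j}E_{j,j+1}$, with indeterminates $c_{l,j}$ and matrix units $E_{j,j+1}$. In entry $(1,d+1)$, distinct words give distinct monomials.

## 3. Few blocks suffice

In this section, variables commute. A *block* is a tuple of variables of one fixed length.

**Lemma 4 (isolation).** Let $H(a_1,\dots,a_q;b_1,\dots,b_q)$ be a nonzero polynomial in $2q$ disjoint blocks. Suppose it is a sum of at most $W$ products $P(a)Q(b)$. Then there is $J\subseteq[q]$ with $|J|\le\log W$ such that $H$ remains nonzero after setting $b_i=a_i$ for all $i\notin J$.

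*Proof.* Choose an inclusion-minimal $J$ for which the resulting polynomial $H_J$ is nonzero. Such a set exists because $H_{[q]}=H$. By minimality, $H_J$ vanishes when we also set $b_i=a_i$ for any one $i\in J$.

Take new blocks $c_i^0,c_i^1$ for $i\in J$, and $c_i$ for $i\notin J$. For $e\in\{0,1\}^J$, let $c^e$ be the $q$-tuple whose $i$th block is $c_i^{e_i}$ if $i\in J$, and $c_i$ otherwise. Over the field of rational functions in these variables, the matrix
$$\big(H(c^e;\,c^{\mathbf 1-e'})\big)_{e,e'\in\{0,1\}^J}$$
has rank at most $W$.

If $e\ne e'$, the two arguments agree outside $J$ and at some $i\in J$, so the entry is zero. If $e=e'$, the entry is $H_J$ with its variables renamed injectively, so it is nonzero. Hence $2^{|J|}\le W$. ∎

Let $\mathcal A$ be the polynomial ring in one block. We identify $\mathcal A^{\otimes m}$ with the polynomial ring in $m$ disjoint blocks.

**Lemma 5.** Let $0\ne G\in\mathcal A^{\otimes m}$ have width at most $W$, and let $r\ge1+\lceil\log m\rceil\lfloor\log W\rfloor$. Let $\theta_1,\dots,\theta_r$ be disjoint blocks. Then there is a map $\chi:[m]\to[r]$ such that
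$$G(\theta_{\chi(1)},\dots,\theta_{\chi(m)})\ne0.$$

*Proof.* We show by induction on $j$ that $1+j\lfloor\log W\rfloor$ blocks suffice when $m\le2^j$. The case $m=1$ is trivial. Otherwise split the positions into a left and a right interval, each nonempty and of length at most $2^{j-1}$. Put $q=1+(j-1)\lfloor\log W\rfloor$.

Take a nonzero coefficient of $G$ with respect to the right variables. By (W1), it has width at most $W$. By induction, we can assign blocks from $a_1,\dots,a_q$ to the left positions so that this coefficient stays nonzero. Then $G$ stays nonzero as well.

Next take a nonzero coefficient of the resulting polynomial with respect to the $a$-variables. It arises from $G$ by grouping the left factors and applying a functional, so it has width at most $W$. By induction, we can assign blocks from $b_1,\dots,b_q$ to the right positions and keep it nonzero.

We now have a nonzero polynomial $H(a;b)$ that is a sum of at most $W$ products $P(a)Q(b)$. Lemma 4 reduces the number of distinct blocks to at most $q+\lfloor\log W\rfloor$. ∎

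## 4. Reusing the dimensions

Fix $n$ and $r$, and let $k$ be a power of $p$. From now on,
$$\mathcal A=F[\xi,y,z].$$
Here $z$ is one variable, $y=(y_1,\dots,y_n)$, and $\xi=(\xi_{l,j,c})$ with $l\in[n]$, $0\le j<k$ and $c\in\mathbb Z/k$.

Let $P$ be a square matrix acting on the vector $\xi$, and let $U\in M_k(F)$. Define an $F$-linear map $\rho_{P,U}:\mathcal A\to M_k(\mathcal A)$ by
$$\rho_{P,U}\big(a(\xi,y)z^j\big)=z^j\operatorname{diag}\big(a(\xi,y),a(P\xi,y),\dots,a(P^{k-1}\xi,y)\big)\,U^j .$$
For $P=I$ and $U=I$, this is the scalar embedding $\rho_{I,I}(a)=aI$.

### Generic matrices

Let $\sigma$ be the shift $(\sigma\xi)_{l,j,c}=\xi_{l,j,c+1}$. Index rows and columns by $\mathbb Z/k$, and let $\Pi$ be the permutation matrix with ones in positions $(c,c+1)$. Write $\rho=\rho_{\sigma,\Pi}$. This is the usual matrix presentation of a cyclic algebra.

The map $\rho$ is injective, since row $0$ of $\rho(a)$ sums to $a$. Its image is a ring: $\rho(1)=I$, and, since $\sigma^k=I$,
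$$\rho\big(a(\xi,y)z^i\big)\,\rho\big(b(\xi,y)z^j\big)=\rho\big(a(\xi,y)\,b(\sigma^i\xi,y)\,z^{i+j}\big).$$

Put
$$X_l=\rho\Big(\sum_{j=0}^{k-1}\xi_{l,j,0}\,z^j\Big).$$
Entry $(c,c+j)$ of $X_l$ is $z^j\xi_{l,j,c}$. These entries are algebraically independent, so $X=(X_1,\dots,X_n)$ is a generic tuple.

There is therefore a linear map $\mu:F\langle x_1,\dots,x_n\rangle\to F[\xi,z]$ defined by
$$\rho(\mu(u))=u(X).$$
Its kernel consists exactly of the identities of $M_k$. For a word $w$, the polynomial $\mu(w)$ is homogeneous of degree $|w|$ in $\xi$.

### Null tensors

Let $\theta_i=(\xi^{(i)},y^{(i)},z^{(i)})$, for $i\in[r]$, be disjoint copies of the variables. Let $Z_1,\dots,Z_r$ be further independent generic $k\times k$ matrices. Define a linear map on $\mathcal A^{\otimes m}$ by the ordered product
$$\operatorname{Ev}_{P,U}(a_1\otimes\dots\otimes a_m)=\prod_{j=1}^m\Big(\sum_{i=1}^r\rho_{P,U}(a_j)(\theta_i)\,Z_i\Big).$$
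Call $G$ *$(P,U)$-null* if $\operatorname{Ev}_{P,U}(G)=0$ as a matrix of polynomials in the $\theta_i$ and the entries of the $Z_i$.

**Lemma 6.** Suppose $0\ne G\in\mathcal A^{\otimes m}$ is $(\sigma,\Pi)$-null and has width at most $W$. Then, over some field of characteristic $p$, there is a nonzero $(I,I)$-null tensor with $m$ factors and width at most $W$.

*Proof.* We repeatedly use the following specialization. Let $\mathcal O$ be a valuation ring, and let $P,U$ have entries in $\mathcal O$. Suppose $G\ne0$ is $(P,U)$-null over the fraction field of $\mathcal O$. It has finitely many nonzero coefficients in the monomial basis. Divide by one of least valuation, and reduce modulo the maximal ideal.

The result $\bar G$ is nonzero. By (W2), its width is no larger than that of $G$. It is $(\bar P,\bar U)$-null, because the coefficients of $\operatorname{Ev}_{P,U}(G)$ are integer polynomials in the entries of $P,U$ and the coefficients of $G$.

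*Step 1: pass to characteristic $p$.* If $F$ has characteristic zero, extend the $p$-adic valuation of $\mathbb Q$ to $F$. This is possible by Chevalley's theorem that a valuation extends to every field extension. Now specialize. Since $\sigma$ and $\Pi$ are permutation matrices, the result is still $(\sigma,\Pi)$-null. So we may assume that $F$ has characteristic $p$.

Since $k$ is a power of $p$,
$$(\sigma-I)^k=\sigma^k-I=0,\qquad(\Pi-I)^k=\Pi^k-I=0.$$
Each of $\sigma,\Pi$ is thus conjugate over $F$ to an upper unitriangular matrix. Further conjugation by $\operatorname{diag}(1,\varepsilon,\varepsilon^2,\dots)$ multiplies entry $(a,b)$ by $\varepsilon^{b-a}$. Hence each is conjugate over $F(\varepsilon)$ to a matrix over $F[\varepsilon]$ that equals $I$ modulo $\varepsilon$.

*Step 2: remove $\sigma$.* Choose $Q$ over $F(\varepsilon)$ such that $Q^{-1}\sigma Q$ has this form. Let $G^Q$ be obtained by applying $a(\xi,y,z)\mapsto a(Q\xi,y,z)$ to every factor. This linear map is invertible, so $G^Q$ is nonzero and has the same width as $G$. From the definition,
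$$\rho_{Q^{-1}\sigma Q,\,\Pi}\big(a(Q\xi,y,z)\big)=\rho_{\sigma,\Pi}(a)(Q\xi,y,z).$$
Thus $G^Q$ is $(Q^{-1}\sigma Q,\Pi)$-null. Specializing with $\mathcal O=F[\varepsilon]_{(\varepsilon)}$ gives a nonzero $(I,\Pi)$-null tensor $G'$ of width at most $W$.

*Step 3: remove $\Pi$.* When $P=I$, the diagonal matrices in the definition of $\rho_{P,U}$ are scalar. So, for every invertible $T$,
$$\rho_{I,\,T^{-1}\Pi T}(a)=T^{-1}\rho_{I,\Pi}(a)\,T.$$
Conjugating the $Z_i$ as well shows that $G'$ is $(I,T^{-1}\Pi T)$-null. Choose $T$ over $F(\varepsilon)$ so that $T^{-1}\Pi T$ has entries in $F[\varepsilon]$ and equals $I$ modulo $\varepsilon$. Specialize once more. ∎

**Proposition 7.** Suppose $k$ is a power of $p$, $\mathsf H(k,m,W)$ holds, and $r\ge1+\lceil\log m\rceil\lfloor\log W\rfloor$. Then no nonzero $G\in\mathcal A^{\otimes m}$ of width at most $W$ is $(\sigma,\Pi)$-null.

*Proof.* Otherwise Lemma 6 gives a nonzero $(I,I)$-null tensor $G'$ of width at most $W$, over a field $\kappa$ of characteristic $p$. Over $\kappa(\theta_1,\dots,\theta_r)$, define a polynomial in noncommuting variables $u_1,\dots,u_r$ by
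$$g=\sum_{\chi:[m]\to[r]}G'(\theta_{\chi(1)},\dots,\theta_{\chi(m)})\;u_{\chi(1)}\cdots u_{\chi(m)} .$$
It is homogeneous of degree $m$, and it is nonzero by Lemma 5. It arises from $G'$ by extending the field and applying $a\mapsto\sum_i a(\theta_i)u_i$ to each factor. So its width is at most $W$.

Finally,
$$g(Z_1,\dots,Z_r)=\operatorname{Ev}_{I,I}(G')=0.$$
Thus $g$ is an identity of $M_k$, contradicting $\mathsf H(k,m,W)$. ∎

The order of these steps matters. Specialization may destroy a particular nonvanishing assignment of blocks. It preserves the width bound, so Lemma 5 supplies an assignment afterwards.

## 5. Squaring the degree

**Proposition 8.** Let $k$ be a power of $p$, let $D\ge2$ be an integer, and let $W\ge1$. For every integer $r\ge1+\lceil\log D\rceil\log(D^2W)$,
$$\mathsf H(k,\,D,\,D^2W)\quad\Longrightarrow\quad\mathsf H(rk,\,D^2,\,W).$$

*Proof.* Let $f\ne0$ be homogeneous of degree $d\le D^2$ and width at most $W$. Suppose it is an identity of $M_{rk}$. Then $d\ge1$. Put
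$$m=\Big\lceil\frac{d+1}{D+1}\Big\rceil\le D,$$
and define $G\in\mathcal A^{\otimes m}$ by
$$G=\sum_w f_w\sum_{w=w_1x_{l_1}w_2\cdots x_{l_{m-1}}w_m}\mu(w_1)y_{l_1}\otimes\dots\otimes\mu(w_{m-1})y_{l_{m-1}}\otimes\mu(w_m). \tag{2}$$
The inner sum runs over all choices of $m-1$ positions in $w$. The segments $w_j$ may be empty. We prove three claims that together contradict Proposition 7.

**Claim 1: $G$ has width at most $D^2W$.** Consider the cut after factor $j$, where $1\le j<m$. Group the terms of (2) by the length $a$ of the prefix $u=w_1x_{l_1}\cdots w_jx_{l_j}$. This gives
$$G=\sum_{a=1}^d\ \sum_{|u|=a,\ |v|=d-a}f_{uv}\;\Phi(u)\otimes\Psi(v).$$
Here $\Phi(u)$ sums the first $j$ tensor factors over the factorizations of $u$, and $\Psi(v)$ sums the remaining factors over the factorizations of $v$. For each $a$, the inner sum has rank at most $W$. The total rank is at most $dW\le D^2W$.

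**Claim 2: $G\ne0$.** By the choice of $m$, there are integers $0\le\ell_j\le D$ with $\ell_1+\dots+\ell_m+m-1=d$. View $f$ as an element of
$$V^{\otimes\ell_1}\otimes V\otimes V^{\otimes\ell_2}\otimes\dots\otimes V\otimes V^{\otimes\ell_m}.$$
Consider the component of $G$ that has $\xi$-degree $\ell_j$ in factor $j$ for every $j$. It is obtained from $f$ by applying $\mu$ to each segment $V^{\otimes\ell_j}$, followed by the injective maps
$$F[\xi,z]\otimes V\to\mathcal A,\qquad a\otimes x_l\mapsto ay_l.$$

Apply $\mu$ to the segments one at a time. Suppose the tensor is nonzero just before we treat segment $j$. Apply coordinate functionals to all factors outside that segment, chosen so that the result $u\in V^{\otimes\ell_j}$ is nonzero. By (W1), $u$ has width at most $W$. Its degree is at most $D$, so the hypothesis gives $\mu(u)\ne0$.

The functionals commute with applying $\mu$ to segment $j$. Hence the tensor remains nonzero after that step. After all $m$ steps, the chosen component of $G$ is nonzero.

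**Claim 3: $G$ is $(\sigma,\Pi)$-null.** Define matrices made of $k\times k$ blocks by
$$A_l=\operatorname{diag}\big(X_l(\theta_1),\dots,X_l(\theta_r)\big),\qquad R=(I\ \cdots\ I),\qquad
C_l=\begin{pmatrix}y_l^{(1)}Z_1\\ \vdots\\ y_l^{(r)}Z_r\end{pmatrix}. \tag{3}$$
Define $C_0$ in the same way, with $y_0=1$. Substitute the $rk\times rk$ matrices
$$x_l\longmapsto A_l+\varepsilon\,C_lR.$$
In the automaton, $A_l$ is the skip transition and $C_lR$ is the encode transition. For every word $w$ and $0\le l\le n$,
$$R\,w(A)\,C_l=\sum_{i=1}^r\rho\big(\mu(w)y_l\big)(\theta_i)\,Z_i .$$
It follows that $\operatorname{Ev}_{\sigma,\Pi}(G)$ is the coefficient of $\varepsilon^{m-1}$ in
$$R\;f(A_1+\varepsilon C_1R,\dots,A_n+\varepsilon C_nR)\;C_0 .$$
This expression is zero because $f$ is an identity of $M_{rk}$. ∎

**Theorem 9.** Let $B\ge2$ and $t\ge0$ be integers, let $D=B^{2^t}$, and let $W\ge1$. Then $\mathsf H(K,D,W)$ holds for every integer
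$$K\ \ge\ pB\,\big(p\log^2(WD^2)\big)^t .$$

*Proof.* Let $k_0$ be the least power of $p$ exceeding $B$, so $k_0\le pB$. The case $t=0$ follows from (1).

For $t\ge1$, put $N=WD^2\ge16$, $D_i=B^{2^i}$ and $W_i=N/D_i^2$. For $i<t$,
$$D_{i+1}=D_i^2,\qquad D_i^2W_{i+1}=W_i\le N,\qquad\log D_i\le\tfrac14\log N.$$
In particular, $1+\lceil\log D_i\rceil\log W_i\le\log^2N$.

Let $q$ be the least power of $p$ that is at least $\log^2N$, so $q\le p\log^2N$. By (1), $\mathsf H(k_0,D_0,W_0)$ holds. Applying Proposition 8 repeatedly with $r=q$ gives $\mathsf H(q^ik_0,D_i,W_i)$ for all $i\le t$. Finally, $D_t=D$ and $W_t=W$. ∎

## 6. Proofs of Theorems 1 and 2

**Dimension bounds.** Every homogeneous component of an identity of $M_K$ is again an identity, as one sees by comparing degrees in the generic entries. By Lemma 3, it therefore suffices to prove $\mathsf H(K,S,S)$.

Apply Theorem 9 with $B=2$, $W=S$ and $t=\lceil\log\log S\rceil$. Then $S\le D\le S^2$, so $\log(WD^2)\le5\log S$. This gives the dimension bound of Theorem 2. Taking $S=2^s$ gives that of Theorem 1.

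**Algorithms.** If $f\ne0$, some entry of its value at generic $K\times K$ matrices is a nonzero polynomial of degree less than $2^s$. Choose the matrix entries independently and uniformly from a set of $2^{s+1}$ field elements, extending the field if necessary. By the Schwartz–Zippel lemma [Sch80], the value is nonzero with probability at least $1/2$.

For an explicit circuit over $\mathbb Z$, expand each matrix operation entrywise. This gives a commutative circuit of size $O(sK^3)$ with $K^2$ outputs, all of which are zero exactly when $f=0$. Identity testing for commutative integer circuits of unrestricted degree is in coRP [Sch80, IM83]. The stated running time follows.

**Lower bounds.** Fix $p$. If a nonzero identity of $M_K$ has an ABP of size $S$, the dimension bound gives $\log K=O((\log\log S)^2)$. This is the first lower bound.

Suppose also that the degree is at most $K^a$. Take $B=\lceil\sqrt K\rceil$ and $t=\lceil\log2a\rceil$. Then $D=B^{2^t}\ge K^a$ and $\log D=O(\log K)$. Theorem 9 forces
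$$K<pB\big(p\log^2(SD^2)\big)^t.$$
Hence $\log S=\Omega(K^{1/(4t)})$. ∎

## 7. Circuits with inverses

A *rational circuit* may also contain inverse gates [HW15]. It is *defined* at a matrix tuple if every inverse gate receives an invertible matrix. It is *nonzero* if it is defined and has a nonzero value at some matrix tuple over an extension of $F$. Its *height* is the largest number of inverse gates on a path.

Unfolding the circuit and applying [DM17] gives a sufficient dimension of $2^{O(s)}$. Proposition 7 improves this to quasipolynomial dimension for logarithmic height.

**Theorem 10.** For $s\ge2$ and $h\ge0$, there is $K\le(ps)^{O(h+\log s)}$ such that every nonzero rational circuit of size at most $s$ and height at most $h$ is defined and nonzero at generic $K\times K$ matrices.

We use Amitsur's theorem [Row80]: generic $k\times k$ matrices lie in a division subring of the matrix ring over the rational function field of their entries. So a nonzero value of a rational circuit at generic matrices is invertible.

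We also use the elementary fact that a circuit defined at some tuple is defined at the generic tuple of that size, and its generic value specializes to its value at the given tuple.

*Proof.* By Section 6, there is a power $k_0\le(ps)^{O(\log s)}$ of $p$ satisfying $\mathsf H(k_0,2^s,2^s)$. Let $r$ be the least power of $p$ with $r\ge1+s^2$.

**Claim.** Let $k\ge k_0$ be a power of $p$. If a nonzero rational circuit $g$ of size at most $s$ is defined at generic $k\times k$ matrices, then it is defined and nonzero at generic $rk\times rk$ matrices.

The claim gives the theorem with $K=r^{h+1}k_0$, by induction on $h$. A circuit of height zero is defined everywhere. For height $h\geq 1$, the input to each inverse gate is a nonzero circuit of height at most $h-1$. By induction and Amitsur's theorem, it is invertible at generic matrices of size $r^hk_0$, so the claim applies.

We now prove the claim.

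*A coefficient ring.* Let $\mathcal C$ be the ring of $\sigma$-invariant polynomials in $\xi$ and $z^k$. For $c\in\mathcal C$ we have $\rho(ca)=c\rho(a)$. Put
$$\mathcal D=\{\rho(a)/c:\ a\in F[\xi,z],\ 0\ne c\in\mathcal C\}.$$
The variables $\xi$ and $z$ are integral over $\mathcal C$, so $\mathcal D$ is a finite-dimensional algebra over the fraction field of $\mathcal C$. It therefore contains the inverse of each of its elements that is invertible as a matrix. In particular, all gate values at $X$ lie in $\mathcal D$.

*Taylor expansion.* With tensor products over $F$, let
$$\mathcal T=\prod_{m\ge1}(\mathcal D\otimes V)^{\otimes(m-1)}\otimes\mathcal D.$$
Multiply series by concatenating tensors and multiplying the two adjacent $\mathcal D$-factors. A series is invertible if its first term is invertible in $\mathcal D$. So we can evaluate $g$ at $x_l\mapsto X_l+1\otimes x_l\otimes1$, obtaining $\hat g\in\mathcal T$.

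Let $L$ be an extension of $F$. A unital $F$-algebra homomorphism $\pi:\mathcal D\to M_N(L)$, together with matrices $Y_l\in M_N(L)$, induces a ring homomorphism $\mathcal T\to M_N(L[[\varepsilon]])$:
$$a_1\otimes x_{l_1}\otimes\dots\otimes a_m\longmapsto\varepsilon^{m-1}\pi(a_1)Y_{l_1}\cdots\pi(a_m). \tag{4}$$
It sends $\hat g$ to $g(\pi(X)+\varepsilon Y)$.

Suppose $g$ has a nonzero value in dimension $b$. By taking direct sums, it has one in dimension $kb$. Take $\pi(a)=a\otimes I_b$ and let $Y$ be generic. Then $\pi(X)+\varepsilon Y$ is a generic tuple of size $kb$, so $\hat g\ne0$.

*Bounding order and width.* For an $F$-linear functional $\lambda$ on $\mathcal D$, define an operator $\partial_{\lambda,l}$ on $\mathcal T$ as follows. It kills the first term. In every other term, it contracts the initial factor $\mathcal D\otimes V$ using $\lambda$ and the coefficient of $x_l$.

Let $H_u$ be the smallest $F$-subspace containing $u$ and stable under all these operators. If $u_1$ is the first term of $u$, then
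$$\partial_{\lambda,l}(uv)=(\partial_{\lambda,l}u)\,v+\partial_{\lambda',l}v,\qquad\text{where }\lambda'(a)=\lambda(u_1a).$$
Thus $H_{uv}\subseteq H_uv+H_v$.

If $u$ is invertible, the map $\lambda\mapsto\lambda'$ is onto. Applying the product rule to $uu^{-1}=1$ then shows that $H_uu^{-1}+Fu^{-1}$ is stable. So $\dim H_{u^{-1}}\le\dim H_u+1$. Inputs have $\dim H_u\le 2$, and dimensions are subadditive under sums. Therefore $\dim H_{\hat g}\le2^s$.

Let $\hat g_m$ be the first nonzero term of $\hat g$. Successive contractions give elements of $H_{\hat g}$ whose first nonzero terms have indices $m,m-1,\dots,1$. They are linearly independent, so $m\le2^s$.

Contracting the first $j$ factors of $\hat g_m$ gives the term of index $m-j$ of an element of $H_{\hat g}$. Hence $\hat g_m$ has width at most $2^s$.

*Applying Proposition 7.* Multiply each $\mathcal D$-factor of $\hat g_m$ by a common denominator $c\in\mathcal C$. Then apply $\rho^{-1}$ and replace $x_l$ by $y_l$. This gives a nonzero $G\in\mathcal A^{\otimes m}$ of width at most $2^s$.

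In (3), replace $Z_i$ by $c(\theta_i)Z_i$. In (4), take
$$\pi(a)=\operatorname{diag}(a(\theta_1),\dots,a(\theta_r)),\qquad Y_l=C_lR.$$
The circuit is defined at the $rk\times rk$ tuple $\pi(X)+\varepsilon Y$. The coefficient of $\varepsilon^{m-1}$ in $R\,g(\pi(X)+\varepsilon Y)\,C_0$ is $\operatorname{Ev}_{\sigma,\Pi}(G)$, which is nonzero by Proposition 7. This proves the claim. ∎

## 8. What remains open

The argument loses a factor polynomial in $s$ in each of $\lceil\log s\rceil$ rounds. Whether dimension $s^{O(1)}$ suffices remains open.

Lemma 6 needs $k$ to be a power of $p$. Theorem 1 is therefore quasipolynomial in characteristic zero and in characteristic $p\le s^{O(1)}$, but it gives no bound uniform over all positive characteristics.
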